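\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\M{\mathcal M}
\newcommand\bM{\overline{\mathcal M}}
\newcommand\cN{\mathcal N}
\newcommand\bN{\overline{\mathcal N}}
\newcommand\E{\mathbb E}
\newcommand\Q{\mathbb Q}
\newcommand\area{\operatorname{area}}
\newcommand\modu{\operatorname{mod}}
\newcommand\Sym{\operatorname{Sym}}

\begin{document}

\title[Holomorphic tensors on the moduli space of curves]
{Holomorphic tensors of small degree on the moduli space of curves and its covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of complex curves of genus $g$ carries no
nonzero holomorphic covariant tensor of positive degree less than
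$cg/\log g$. It does carry a symmetric differential of degree $2g$. The
vanishing holds, with $c$ depending only on $\ell$, on every finite \'etale
cover whose ramification indices along the boundary divide $\ell$. It follows
from a vanishing theorem for products of cotangent line bundles on
$\bM_{g,n}$, which is also sharp up to a logarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to find, up to a factor logarithmic in the genus, the least degree
of a nonzero holomorphic tensor on the moduli space of curves. This problem is
the counterpart for curves of the study of Siegel modular forms of small
weight.

Let $\M_{g,n}\subset\bM_{g,n}$ be the moduli stacks of smooth and of stable
complex curves of genus $g$ with marked points $z_1,\dots,z_n$. Let $\pi$ be
the universal curve over $\bM_g$, with dualizing sheaf $\omega$, and set
$\E_b=\pi_*\omega^{\otimes b}$ for $b\ge1$. Thus $\E_1$ is the Hodge bundle,
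and $\E_2$ restricts to the cotangent bundle $\Omega$ of $\M_g$. A {\em tensor
of degree $k$} is a holomorphic section of $\Omega^{\otimes k}$. Differential
forms and symmetric differentials are special cases.

On the moduli space $\mathcal A_g$ of principally polarized abelian varieties,
the theorems of Freitag \cite{Fr1} and Weissauer \cite{We} imply that there is
no nonzero tensor of degree $k$ for $0<k<g$. Their proofs use the action of
$Sp_{2g}$ on the Siegel half space, which has no analogue for Teichm\"uller
space.

For $\M_g$ two kinds of results are available. Holomorphic $1$-forms on $\M_g$
and on certain covers are treated in \cite{Ha,FPT,FNPT}. Logarithmic $k$-forms
inject into cohomology, so they vanish in a stable range by the theorems of
Harer \cite{Har} and Madsen and Weiss \cite{MW}; see \cite{Pu} for abelian
level structures. A tensor which is not alternating does not define a
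cohomology class. We are not aware of an earlier result which decides, for
large $g$, even whether $\M_g$ has a nonzero symmetric differential of degree
$2$. For the relation between symmetric differentials and fundamental groups,
see \cite{BKT,Kl}.

Let $\cN\to\M_{g,n}$ be a connected finite \'etale cover. We say that it has
{\em level $\ell$} if the corresponding subgroup of the mapping class group
contains the $\ell$th powers of all Dehn twists. Every cover has some level,
and for $g\ge2$ there are infinitely many covers of each large prime level
\cite{Fu}. Let $\bN$ be the normalization of $\bM_{g,n}$ in $\cN$. Let $L_i$
be the line bundle on $\bM_{g,n}$ whose fiber is the cotangent line at $z_i$.
For a {\em weight} $a=(a_1,\dots,a_n)\in\mathbb Z_{\ge0}^n$, set
\[
 L^a=L_1^{\otimes a_1}\otimes\dots\otimes L_n^{\otimes a_n},\qquad
 \beta=\beta(a,\ell)=\sum_{i=1}^n\sqrt{\ell a_i}.
\]
If $a\ne0$, then $L^a$ is nef and big. Its large powers therefore have many
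sections, and intersection numbers alone cannot show that $L^a$ has none.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $\cN$ is a
cover of $\M_{g,n}$ of level $\ell$, and $H^0(\bN,L^a)\ne0$ for a weight
$a\ne0$, then
\[
 g\le C\beta\log(2\beta).
\]
On the other hand, for all $g\ge2$ and $n\ge1$ there is a weight $a\neq0$ with
$\sum_i\sqrt{a_i}\le2g$ and $H^0(\bM_{g,n},L^a)\ne0$.
\end{theorem}

For example, the least $b\ge1$ with $H^0(\bM_g,\E_b)\ne0$ lies between a
positive constant times $g^2/(\log g)^2$ and $4g^2$. Theorem \ref{thm:main} is
the combination of Lemma \ref{lem:cover}, Theorem \ref{thm:multi} and
Proposition \ref{prop:theta}. From it we obtain the following result, in which
no condition at the boundary is imposed.

\begin{theorem}\label{thm:tensor}
There is an absolute constant $c>0$ with the following property. Let $g\ge3$,
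and let $\cN$ be a cover of $\M_g$ of level $\ell$. If
\begin{equation}\label{eq:range}
 1\le k<\frac{c\,g}{\ell+\sqrt\ell\,\log g},
\end{equation}
then $\Omega^{\otimes k}$ and $\E_1^{\otimes k}$ have no nonzero holomorphic
section on $\cN$. The bundles $\Sym^{2g}\Omega$ and $\E_1^{\otimes4g}$ have
nonzero holomorphic sections on $\M_g$, and hence on $\cN$.
\end{theorem}

For fixed $\ell$, the least positive degree of a nonzero tensor on $\cN$ is
therefore $g^{1+o(1)}$, whatever the degree of the cover. The same holds for
symmetric differentials. We do not determine the exact order of growth: we do
not know whether the logarithm, or the dependence on $\ell$, can be removed.

\begin{corollary}\label{cor:model}
Let $\cN$ be as in Theorem \ref{thm:tensor}, and let $Z$ be a smooth
projective variety birational to its coarse space. If \eqref{eq:range} holds,
then $H^0(Z,\Omega_Z^{\otimes k})=0$, and in particular $h^{k,0}(Z)=0$. If it
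holds for $k=2$, then $H^2(Z;\Q)$ is spanned by divisor classes.
\end{corollary}

The proof of Theorem \ref{thm:main} has two parts. First, every section of
$L^a$ vanishes at the curves having an unmarked tail of genus $3$. Otherwise
its expansion to second order in the smoothing parameter would produce a
holomorphic family of projective connections over $\M_3$. This is related to
Keel's theorem \cite{Ke} that $L_1$ is not semiample in characteristic zero. A
similar obstruction is familiar in conformal field theory at central charge
zero \cite{Gu}.

Second, a nonzero section vanishing on the whole boundary must have large
weight. Here we adapt the maximum principle argument for Siegel cusp forms
(see \cite{Fr2}), by pinching many annuli at once, all far from the marked
points. Annuli of modulus about $1/\log g$ were used by Buser and Sarnak
\cite{BS} in the study of Jacobians, and large systems of short loops were
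constructed in \cite{BPS}.

In Section \ref{sec:multi} we replace sections on covers by many-valued
sections on $\bM_{g,n}$, which we call multiforms. Sections \ref{sec:tail} and
\ref{sec:cusp} contain the two parts just described, and Section
\ref{sec:bounds} combines them. The statement about hyperbolic surfaces needed
in Section \ref{sec:cusp} is proved in Section \ref{sec:annuli}. Section
\ref{sec:open} treats the open moduli space.

\section{The line bundles $L^a$ and multiforms}\label{sec:multi}

\subsection{Conventions}
Hyperbolic metrics are complete and have curvature $-1$. We write $N_r(S)$ for
the closed $r$-neighborhood of a set $S$. An {\em essential annulus} in a
surface is a smoothly embedded closed annulus whose core bounds neither a disc
nor a once-punctured disc. If the interior of an annulus $A$ is conformal to
$\{r<|w|<1\}$, then $\modu A=\frac1{2\pi}\log\frac1r$. The symbols
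$c_1,c_2,C_0,C_1,\dots$ denote positive absolute constants.

We refer to \cite{ACG} for the standard facts on $\bM_{g,n}$ used below. A
{\em chart} is the base $U$ of a universal deformation of a stable pointed
curve. It is a polydisc with coordinates including the {\em node parameters}
$t_1,\dots,t_r$, the family being given by $xy=t_j$ near the $j$th node. The
boundary is $\{t_1\cdots t_r=0\}$. Let $U_\ell\to U$ be the branched cover
$t_j=\tau_j^\ell$.

A {\em framing} of a pointed curve is a tuple $\xi$ of nonzero tangent vectors
$\xi_i$ at the points $z_i$. We regard a section of $L^a$ as a function of
framed curves, holomorphic in families and homogeneous of degree $a_i$ in
$\xi_i$.

Suppose that the two branches of a node carry coordinates $x,y$, mapping discs
free of other special points onto the unit disc. For $0<|t|<1$, the {\em
plumbing $xy=t$} is obtained by deleting $\{|x|\le|t|\}$ and $\{|y|\le|t|\}$
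and identifying the two remaining annuli by $xy=t$. Together with the nodal
curve at $t=0$, these curves form a holomorphic family. If $x,y$ are only
germs of coordinates, the plumbing is defined for small $t$.

\subsection{Multiforms}
A {\em multiform} of weight $a$ and level $\ell$ on $\bM_{g,n}$ is a
polynomial
\[
 P(T)=T^d+s_1T^{d-1}+\dots+s_d,\qquad s_j\in H^0(\bM_{g,n},L^{ja}),
\]
such that every point has a chart $U$ for which
$P=\prod_{\nu=1}^d(T-f_\nu)$ with holomorphic sections $f_\nu$ of $L^a$ on
$U_\ell$. The $f_\nu$ are the {\em branches} of $P$. We say that $P$ {\em
vanishes} at a point if all its branches do, and that $P$ is {\em nonzero} if
it does not vanish everywhere. A {\em cusp multiform} is one which vanishes at
every singular curve.

\begin{lemma}\label{lem:cover}
If $\cN$ has level $\ell$ and $H^0(\bN,L^a)\ne0$, then there is a nonzero
multiform of weight $a$ and level $\ell$ on $\bM_{g,n}$.
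\end{lemma}

\begin{proof}
The fundamental group of the complement of the boundary in a chart $U$ is
generated by loops which map to Dehn twists. Hence $\cN$ becomes trivial over
the complement of the boundary in $U_\ell$. Each sheet extends to a map
$U_\ell\to\bN$, because $U_\ell$ is smooth and $\bN\to\bM_{g,n}$ is finite.
The characteristic polynomial of a nonzero section is therefore a nonzero
multiform.
\end{proof}

\subsection{Restriction to boundary strata}
For a stable graph $G$ of type $(g,n)$, let
\[
 \iota_G\colon\prod_v\bM_{g_v,n_v}\to\bM_{g,n}
\]
be the gluing map, where $v$ runs over the vertices. Let $a(v)$ be the weight
on the $v$th factor which is $a_i$ at a marked point $z_i$ and $0$ at a branch
of a node. Then $\iota_G^*L^a$ is the external product of the $L^{a(v)}$.

\begin{lemma}\label{lem:restrict}
Let $P$ be a multiform of weight $a$ and level $\ell$. Fix framed curves in
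all the factors except the $v$th. Then $\iota_G^*P$ restricts to a multiform
of weight $a(v)$ and level $\ell$ on $\bM_{g_v,n_v}$. If $a(v)=0$, its
coefficients are constant.
\end{lemma}

\begin{proof}
In suitable charts the $v$th factor is a coordinate subspace, on which each
node parameter either vanishes or remains a node parameter. This gives the
first assertion. The second holds since $\bM_{g_v,n_v}$ is proper and
connected.
\end{proof}

\subsection{The hyperbolic norm}
Suppose that $2g-2+n\ge2$. For a smooth pointed curve $X$, set
\[
 Y=X\setminus\{z_1,\dots,z_n\},\qquad Y_i=Y\cup\{z_i\}.
\]
These surfaces are hyperbolic. Let $|\xi_i|$ be the length of $\xi_i$ in the
hyperbolic metric of $Y_i$. For a multiform $P$, set
\[
 \|P\|(X)=\max_\nu|f_\nu(X,\xi)|\,\prod_i|\xi_i|^{-a_i},
\]
which is independent of $\xi$. The next lemma rests on the logarithmic growth
of this metric on $L_i$ (compare \cite{Wo}), of which we include a proof.

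\begin{lemma}\label{lem:bounded}
If $P$ is a cusp multiform, then $\|P\|$ is bounded on $\M_{g,n}$.
\end{lemma}

\begin{proof}
Forgetting $z_i$ identifies $\bM_{g,n}$ with the universal curve over
$\bM_{g,n-1}$. The bundle $L_i$ becomes the relative dualizing sheaf twisted
by the sections, which is relatively ample. Work over a relatively compact
part of a chart of the base, and give $L_i$ a smooth metric whose curvature is
positive on the fibers. Its dual is a conformal metric $\sigma$ on the
surfaces $Y_i$, with $\Delta\log\sigma>0$.

Choose a function $q\ge0$ on the total space, smooth away from the nodes and
sections, equal to $-\log(|x|^2+|y|^2)$ near a node $xy=t$ and to
$-\log|x|^2$ near a section $x=0$. For $\Lambda\ge1$ set
$\tilde\sigma=\sigma/(\Lambda+q)$. On each $Y_i$,
\[
 \Delta\log\tilde\sigma=\Delta\log\sigma-\frac{\Delta q}{\Lambda+q}
 +\frac{|\nabla q|^2}{(\Lambda+q)^2}.
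\]
Near a node or section use the coordinate $\log x$. In this coordinate
$\sigma$ is bounded, $-\Delta q\ge0$, and $-\Delta q+|\nabla q|^2=4$. The
right-hand side is therefore at least $4/(\Lambda+q)^2$. On the remaining
compact set it is at least $\frac12\Delta\log\sigma$ if $\Lambda$ is large.
Hence the curvature of $\tilde\sigma$ is bounded above by a negative constant.
By the Ahlfors--Schwarz lemma \cite{Ah}, the hyperbolic metric of $Y_i$ is at
least a positive constant times $\tilde\sigma$.

The coordinates $x,y$ above are node parameters of $\bM_{g,n}$. Thus, near any
point of $\bM_{g,n}$, a holomorphic frame of $L_i$ has hyperbolic norm
$O(1+\sum_j\log|t_j|^{-1})$. The branches of $P$ are divisible by
$\prod_j\tau_j$, so $\|P\|$ is bounded near that point. The assertion follows
by compactness.
\end{proof}

\section{Multiforms at curves with a tail of genus $3$}\label{sec:tail}

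\subsection{Projective connections}
A projective connection on a curve assigns to each local coordinate $y$ a
holomorphic function $R_y$, subject to
\[
 R_{\tilde y}=(dy/d\tilde y)^2R_y+\{y,\tilde y\},
\]
where $\{y,\tilde y\}$ is the Schwarzian derivative. Two of them differ by a
quadratic differential. Let $R^F$ be the one given by the Fuchsian
uniformization. We use the following theorem of Zograf and Takhtajan
\cite{ZT}: if $R$ is a holomorphic family of projective connections over an
open subset of Teichm\"uller space, then $R^F-R$ is a smooth $(1,0)$-form, and
$\bar\partial(R^F-R)$ is a nonzero constant times the Weil--Petersson form
$\omega_{WP}$. It has the following known consequence.

\begin{lemma}\label{lem:noproj}
There is no holomorphic family of projective connections over $\M_3$.
\end{lemma}

\begin{proof}
There is a non-isotrivial family of smooth curves of genus $3$ over a compact
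Riemann surface $S$; see \cite{HM}. If $R$ existed, the pullback of
$\omega_{WP}$ to $S$ would be exact. But its integral is positive.
\end{proof}

\subsection{Vanishing along the divisor $\Delta_3$}
For $g\ge5$, let $\Delta_3\subset\bM_{g,n}$ be the image of the gluing map
from $\bM_{g-3,n+1}\times\bM_{3,1}$.

\begin{proposition}\label{prop:tail}
If $g\ge5$, then every multiform $P$ of weight $a\ne0$ on $\bM_{g,n}$ vanishes
on $\Delta_3$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:restrict}, the pullback of $P$ comes from a multiform $P_0$
on $\bM_{g-3,n+1}$. Suppose that $P_0$ is nonzero. Its branches are local
holomorphic functions of $(X,\xi,p)$, where $(X,\xi)$ is a smooth framed
$n$-pointed curve of genus $g-3$ and $p\in X$ is a further point.

We can choose a small open set $\mathcal V$ of such triples, a branch $F_0$
without zeros on $\mathcal V$, and a circle $\Sigma\subset\mathbb C$, so that
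on $\mathcal V$ the branch $F_0$ lies inside $\Sigma$, and the branches not
identically equal to $F_0$ lie outside. Let $\mu$ be the multiplicity of
$F_0$. For a framed stable curve of genus $g$ at which $P$ has no root on
$\Sigma$, set
\[
 F=\frac1{2\pi i\mu}\int_\Sigma\frac{TP'(T)}{P(T)}\,dT.
\]
This function is holomorphic in families. If $(X,\xi,p)\in\mathcal V$ and a
curve of genus $3$ is attached at $p$, its value is $F_0(X,\xi,p)$.

Fix $(X,\xi,p)\in\mathcal V$ and a coordinate $x$ centered at $p$, such that
the disc $\{|x|\le2\}$ lies in its domain and contains no $z_i$. Let $\chi$ be
holomorphic near $\{1\le|x|\le2\}$ and close to the identity. Remove
$\{|x|\le1\}$ from $X$, and glue in a disc with coordinate $x'$ by
$x'=\chi(x)$. Let $D$ be a smooth curve of genus $3$, and $y$ a coordinate
centered at a point of $D$. Denote by $F(\chi,y,t)$ the value of $F$ at the
plumbing $x'y=t$. It is holomorphic in $t$ near $0$, and in any parameters on
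which $\chi$ and $(D,y)$ depend holomorphically. Write
\[
 F(x+u+v/x,\,y,\,t)=F_0(u,v)+F_1(u,v;y)\,t+F_2(u,v;y)\,t^2+\cdots.
\]
The constant term is the value of the branch $F_0$ at the deformed triple, and
does not depend on $(D,y)$. Rescaling $y$ amounts to rescaling $t$, so
\begin{equation}\label{eq:scale}
 F_j(u,v;\lambda y)=\lambda^{-j}F_j(u,v;y)\qquad(\lambda\in\mathbb C^*).
\end{equation}

Let $\tilde y$ be another coordinate with the same center and the same first
derivative, and write
\[
 1/y=1/\tilde y+\alpha_1+\alpha_2\tilde y+\cdots.
\]
At the center we have $d^2y/d\tilde y^2=-2\alpha_1$ and
$\{y,\tilde y\}=-6\alpha_2$. On $\{1\le|x|\le2\}$, the relation $x\tilde y=t$
is equivalent to $\chi_t(x)y=t$, where
\[
 \chi_t(x)=x+\alpha_1t+\alpha_2t^2/x+t^3\kappa(x,t)
\]
with $\kappa$ holomorphic. Hence $F(x,\tilde y,t)=F(\chi_t,y,t)$. Regarding
the coefficient of $\kappa$ as an independent parameter, we see that omitting
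this term changes $F$ by $O(t^3)$. Comparing coefficients gives, at $u=v=0$,
\begin{align}
 F_1(\tilde y)&=F_1(y)+\alpha_1\partial_uF_0,\label{eq:first}\\
 F_2(\tilde y)&=F_2(y)+\alpha_1\partial_uF_1(y)
 +\tfrac12\alpha_1^2\partial_u^2F_0+\alpha_2\partial_vF_0.\label{eq:second}
\end{align}

Suppose that $\partial_uF_0\ne0$. Let the center of $y$ vary over $D$. By
\eqref{eq:scale} and \eqref{eq:first}, $-2F_1/\partial_uF_0$ is a holomorphic
affine connection on $D$, that is, a holomorphic connection on its canonical
bundle. This is impossible, since that bundle has degree $4$. Therefore
$\partial_uF_0=0$.

The parameter $u$ only moves $p$ and translates $x$. So the conclusion just
reached, and \eqref{eq:first}, hold at $(u,0)$ for all small $u$. It follows
that $\partial_u^2F_0=0$, and that $\partial_uF_1(y)$ is the coefficient at
the center of a holomorphic $1$-form $\eta$ on $D$. Write
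$\eta=(\eta_0(y)+\eta_1(y)\,y+\cdots)\,dy$. Then
\[
 \eta_0(y)=\partial_uF_1(y),\qquad
 \eta_1(\tilde y)=\eta_1(y)-2\alpha_1\eta_0(y).
\]
By \eqref{eq:scale} and \eqref{eq:second}, the quantity
$J(y)=F_2(y)+\frac12\eta_1(y)$ satisfies
\[
 J(\lambda y)=\lambda^{-2}J(y),\qquad
 J(\tilde y)=J(y)+\alpha_2\partial_vF_0.
\]
If $\partial_vF_0\ne0$, then $-6J/\partial_vF_0$ is a projective connection on
$D$. It is defined for every smooth $D$ of genus $3$, is compatible with
isomorphisms, and is holomorphic in families. This contradicts Lemma
\ref{lem:noproj}. Therefore $\partial_vF_0=0$.

The triple in $\mathcal V$ was arbitrary. Since $\partial_uF_0=0$, the branch
$F_0$ is locally a function of $(X,\xi)$ alone. Its differential lies in
\[
 H^1\bigl(X,T_X(-2\textstyle\sum_i z_i)\bigr)^*
 =H^0\bigl(X,\omega_X^{\otimes2}(2\sum_i z_i)\bigr).
\]
The derivative $\partial_v$ is the Schiffer variation at $p$, represented by
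the cocycle $x^{-1}\partial_x$. Up to a nonzero constant, it evaluates a
quadratic differential at $p$. Thus $dF_0$ is a quadratic differential
vanishing on an open set of points $p$, and so $dF_0=0$. But $F_0$ is nonzero
and homogeneous of positive degree in some $\xi_i$. This is a contradiction.
\end{proof}

\section{Cusp multiforms}\label{sec:cusp}

In this section $a\ne0$, $I=\{i\mid a_i>0\}$, and $m=2g-2+n$.

\subsection{A Schwarz lemma}

\begin{lemma}\label{lem:schwarz}
Suppose that $m\ge2$. Let $P$ be a cusp multiform of weight $a$ and level
$\ell$, and set $M=\sup\|P\|$. Let $X$ be a smooth pointed curve. For
$i\in I$, let $W_i$ be the closed ball in $Y_i$ with center $z_i$ and radius
$d_i\ge1$. If $A_1,\dots,A_N$ are disjoint essential annuli in $Y$ which miss
all the $W_i$, then
\[
 \|P\|(X)\le M\exp\Bigl(3\sum_{i\in I}a_ie^{-d_i}
 -\frac{2\pi}\ell\sum_{j=1}^N\modu A_j\Bigr).
\]
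\end{lemma}

\begin{proof}
Identify the interior of $A_j$ with $\{r_j<|w_j|<1\}$. Cut $X$ along the
middle circles, and cap off the two sides of each with discs, using the
coordinates $x_j=w_j$ and $y_j=r_j/w_j$. The plumbings $x_jy_j=t_j$, with
$0<|t_j|<1$, give a holomorphic family of smooth pointed curves $X_t$. We have
$X_{(r_1,\dots,r_N)}=X$, and every $X_t$ contains $X\setminus\bigcup_jA_j$.
Choose a framing $\xi$ of $X$ by unit vectors, and use it for all the $X_t$.

Let $i\in I$, and let $f$ be a universal covering of $Y_i$ by the unit disc
with $f(0)=z_i$. It maps the disc of Euclidean radius $\tanh(d_i/2)$ into
$W_i$, which is contained in $X_t$ and contains no other marked point. By the
Schwarz--Pick lemma, $|\xi_i|\le\coth(d_i/2)$ on $X_t$. Since
$\log\coth(d/2)\le3e^{-d}$ for $d\ge1$, the function
$\phi(t)=\max_\nu|f_\nu(X_t,\xi)|$ satisfies
\[
 \phi\le M',\qquad M'=M\exp\Bigl(3\sum_{i\in I}a_ie^{-d_i}\Bigr).
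\]
Moreover, $\log\phi$ is plurisubharmonic.

Let $t_j\to0$ with the other variables fixed. Since $A_j$ is essential, the
family extends to $t_j=0$ with a singular stable fiber. As $P$ is a cusp
multiform, $\phi=O(|t_j|^{1/\ell})$. Thus $\log\phi-\frac1\ell\log|t_1|$ is
subharmonic in $t_1$ and bounded above near $0$. The maximum principle gives
$\phi\le M'|t_1|^{1/\ell}$. Repeating this in the other variables gives
$\phi\le M'\prod_j|t_j|^{1/\ell}$. Now set $t_j=r_j$.
\end{proof}

\subsection{The weight of a cusp multiform}
We need the following statement, whose proof occupies Section
\ref{sec:annuli}.

\begin{proposition}\label{prop:annuli}
There are absolute constants $c_1,c_2>0$ and $m_0\ge2$ with the following
property. Let $Y$ be a connected hyperbolic Riemann surface of area $2\pi m$,
where $m\ge m_0$. Let $W\subset Y$ be a closed set with
$\area N_3(W)\le c_1m$. Then $Y$ contains finitely many disjoint essential
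annuli which miss $W$, and whose moduli have sum at least $c_2m/(\log m)^2$.
\end{proposition}

\begin{theorem}\label{thm:cusp}
If $\bM_{g,n}$ has a nonzero cusp multiform of weight $a\ne0$ and level
$\ell$, then $m\le C_0\beta\log(2\beta)$.
\end{theorem}

\begin{proof}
Set $B=\sum_i\sqrt{a_i}$, so that $\beta=\sqrt\ell\,B\ge1$, and set
$\theta=c_1/(2\pi e^3)$. We may assume that $m\ge m_0$ and $\theta m\ge eB$,
since otherwise the assertion is clear. For $i\in I$ define $d_i\ge1$ by
\[
 e^{d_i}=\theta m\sqrt{a_i}/B.
\]
Then $\sum_ie^{d_i}=\theta m$ and $\sum_ia_ie^{-d_i}=B^2/(\theta m)$.

Let $X$ be any smooth pointed curve, and let $W_i$ be as in Lemma
\ref{lem:schwarz}. The metric of $Y$ is pointwise at least that of $Y_i$, and
their total areas differ by $2\pi$. Hence the $3$-neighborhood of $W_i\cap Y$
in $Y$ lies in the ball of radius $d_i+3$ about $z_i$ in $Y_i$, and its area
in $Y$ is at most
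\[
 2\pi\bigl(\cosh(d_i+3)-1\bigr)+2\pi\le2\pi e^{d_i+3}.
\]
So Proposition \ref{prop:annuli} applies to $W=\bigcup_iW_i\cap Y$. Lemma
\ref{lem:schwarz} gives
\[
 \|P\|(X)\le M\exp\Bigl(\frac{3B^2}{\theta m}
 -\frac{2\pi c_2m}{\ell(\log m)^2}\Bigr)
\]
for the given multiform $P$ and every $X$. By Lemma \ref{lem:bounded} we have
$0<M<\infty$, so the exponent is nonnegative. This means that
$m\le C_1\beta\log m$. Since $\log m\le\sqrt m$, we get
$\log m\le2\log(C_1\beta)$, and the assertion follows.
\end{proof}

\section{Weights of multiforms}\label{sec:bounds}

\subsection{The lower bound}

\begin{theorem}\label{thm:multi}
If $\bM_{g,n}$ has a nonzero multiform $P$ of weight $a\ne0$ and level $\ell$,
then $g\le C\beta\log(2\beta)$, where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
We may assume that $g\ge5$. Among the stable graphs $G$ for which
$\iota_G^*P$ is nonzero, choose one with the most edges. Then $\iota_G^*P$
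vanishes on the boundary of $\prod_v\bM_{g_v,n_v}$. Call a vertex $v$ {\em
heavy} if $a(v)\ne0$, and {\em light} otherwise. There is at least one heavy
vertex. By Lemma \ref{lem:restrict}, the factor of a heavy vertex $v$ carries
a nonzero cusp multiform of weight $a(v)$ and level $\ell$. Set
$m_v=2g_v-2+n_v\ge1$. Since $\sum_v\beta(a(v),\ell)=\beta$, Theorem
\ref{thm:cusp} gives
\begin{equation}\label{eq:heavy}
 \sum_{v\text{ heavy}}m_v\le C_0\beta\log(2\beta).
\end{equation}

Let $G'$ be the stable graph obtained by contracting all the edges, including
loops, whose two ends are light. Since $\iota_G$ factors through $\iota_{G'}$,
the pullback $\iota_{G'}^*P$ is nonzero.

We claim that each light vertex $w$ of $G'$ has $g_w\le2$. Take a point at
which $\iota_{G'}^*P$ does not vanish. By Lemma \ref{lem:restrict}, this
remains true when its component in $\bM_{g_w,n_w}$ is replaced by any other.
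Suppose that $g_w\ge3$. If $(g_w,n_w)=(3,1)$, the glued curve already lies in
$\Delta_3$. Otherwise $(g_w-3,n_w+1)$ is a stable type, because $n_w\ge1$, and
we can choose the component to have an unmarked tail of genus $3$. Both cases
contradict Proposition \ref{prop:tail}. This proves the claim.

Every edge of $G'$ has a heavy end. Hence the number $E$ of edges of $G'$ is
at most $\sum_{v\text{ heavy}}n_v$. The first Betti number of $G'$ and the
number of its light vertices are both at most $E$. Therefore
\[
 g\le\sum_{v\text{ heavy}}g_v+2E+E
 \le\sum_{v\text{ heavy}}(g_v+3n_v)\le9\sum_{v\text{ heavy}}m_v.
\]
Now apply \eqref{eq:heavy}.
\end{proof}

\subsection{Sections obtained from a theta series}
The following examples are built from classical objects.

\begin{proposition}\label{prop:theta}
Let $g\ge2$.
\begin{enumerate}
\item If $b_1+\dots+b_n=g$ with integers $b_i\ge0$, and $a_i=2b_i(b_i+1)$,
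then $H^0(\bM_{g,n},L^a)\ne0$ and $\sum_i\sqrt{a_i}\le2g$.
\item The bundles $\E_1^{\otimes4g}$ and $\Sym^{2g}\Omega$ have nonzero
holomorphic sections on $\M_g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\lambda=\det\E_1$. The theta series of the lattice $E_8$ is a Siegel
modular form of weight $4$ with constant term $1$; see \cite{Fr2}. It defines
a section $\Theta$ of $\lambda^{\otimes4}$ on $\bM_g$, which does not vanish
at a rational curve with $g$ nodes.

Taking the first $b_i$ Taylor coefficients of a differential at each $z_i$
defines a map from $\E_1$ to a bundle of rank $g$ on $\bM_{g,n}$. Its
determinant is a map $\lambda\to\bigotimes_iL_i^{\otimes b_i(b_i+1)/2}$. It is
nonzero, because $H^0(X,\omega_X(-\sum_ib_iz_i))=0$ for general points $z_i$.
Applying its fourth power to $\Theta$ proves (1), since $a_i\le4b_i^2$.

For (2), note first that $\lambda\subset\E_1^{\otimes g}$. Next, the
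determinant of the derivative of the period matrix is a map
$\lambda^{\otimes2}\to\Sym^g\Omega$. It is nonzero, because a sum of Schiffer
variations at $g$ general points $p_j$ gives the nondegenerate quadratic form
$\eta\mapsto\sum_j\eta(p_j)^2$ on $H^0(X,\omega_X)$. Apply its square to
$\Theta$.
\end{proof}

\section{Proof of Proposition \ref{prop:annuli}}\label{sec:annuli}

We first replace $Y$ by a graph of bounded degree. In this graph we find many
small subgraphs which are far apart, and we surround each of them by annuli.
For a finite graph $H$, write $v(H)$ and $e(H)$ for its numbers of vertices
and edges.

\subsection{A graph in $Y$}
Set $\epsilon=1/10$ and $\delta=\epsilon/10$. Let $\alpha$ be the area of a
disc of radius $\delta/2$ in the hyperbolic plane.

\begin{lemma}\label{lem:graph}
Let $Y$ be a connected hyperbolic Riemann surface of area $2\pi m$. There are
a graph $H$ with vertex set $V\subset Y$ and a map $H\to Y$, sending edges to
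paths of length at most $3\delta$, with the following properties.
\begin{enumerate}
\item The balls of radius $\delta/2$ about the points of $V$ are disjoint
embedded discs.
\item $e(H)-v(H)\ge m$.
\item If $K\subset H$ is connected and $b_1(K)\ge2$, then the image of
$\pi_1(K)$ in $\pi_1(Y)$ is not cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
By the collar theorem \cite[Chapter 4]{Bu}, each component of the set where
the injectivity radius is less than $2\epsilon$ is a cusp neighborhood or a
tubular neighborhood of a simple closed geodesic. Let $\gamma$ be the union of
the simple closed geodesics of length less than $2\epsilon$. Let $Y^0$ be
obtained from $Y$ by removing those components which are cusp neighborhoods or
meet $\gamma$. Then $Y^0$ is a compact deformation retract of
$Y\setminus\gamma$, on which the injectivity radius is at least $\epsilon$.
Since the injectivity radius is $1$-Lipschitz, the distance from $Y^0$ to
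$\gamma$ is at least $\epsilon$.

Let $V$ be a maximal subset of $Y^0$ whose points have mutual distances at
least $\delta$ in $Y$. Then (1) holds. Join two points of $V$ by an edge,
mapped to the shortest geodesic, whenever their distance is at most $3\delta$.
These geodesics miss $\gamma$. For a component $S$ of $Y\setminus\gamma$, let
$H_S$ be the part of this graph which maps to $S$.

Divide a path in $Y^0$ into pieces of length at most $\delta$, and choose a
vertex within distance $\delta$ of each division point. Consecutive vertices
are equal or adjacent. Each resulting quadrilateral lies in a ball of radius
$3\delta<\epsilon$ about a point of $Y^0$, which is an embedded disc missing
$\gamma$. Hence $H_S$ is connected, and $H_1(H_S;\Q)\to H_1(S;\Q)$ is
surjective.

In $H_S$ keep a spanning tree and $b_1(S)$ further edges, chosen so that this
map becomes an isomorphism. Let $H$ be the union of these subgraphs. Then
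\[
 e(H)-v(H)=\sum_S(b_1(S)-1)\ge-\sum_S\chi(S)=m.
\]
Finally, (3) holds because the image of $H_1(K;\Q)$ in $H_1(S;\Q)$ has rank at
least $2$, and $\pi_1(S)$ injects into $\pi_1(Y)$.
\end{proof}

By (1), for every set $S\subset Y$ and $r\ge0$ we have
\begin{equation}\label{eq:count}
 \#\bigl(V\cap N_r(S)\bigr)\le\alpha^{-1}\area N_{r+1}(S).
\end{equation}
In particular $v(H)\le C_2m$, and all the degrees in $H$ are at most $C_3$.

\subsection{Small subgraphs with two cycles}
The following is proved by the usual ball growing argument; see for example
\cite{LR}.

\begin{lemma}\label{lem:cycles}
Let $\eta>0$, and let $H'$ be a graph with degrees at most $C_3$ and
$e(H')>(1+\eta)v(H')$. Then $H'$ has a connected subgraph $K$ with $b_1(K)=2$
and at most $4R+2$ edges, where $R=\log v(H')/\log(1+\eta/C_3)$.
\end{lemma}

\begin{proof}
We may assume that no proper induced subgraph satisfies the same inequality.
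Fix a vertex $o$, and let $B_r$ be the subgraph induced on the vertices at
graph distance at most $r$ from $o$. There is an integer $r$ with
$0\le r\le R$ and $v(B_{r+1})\le(1+\eta/C_3)v(B_r)$. At most $\eta\,v(B_r)$
edges leave $B_r$. By minimality, at most $(1+\eta)(v(H')-v(B_r))$ edges have
no end in $B_r$. Hence $e(B_r)>v(B_r)$.

So $B_r$ has two edges outside a spanning tree of shortest paths from $o$. Let
$K$ consist of these two edges and the paths in the tree from $o$ to their
ends.
\end{proof}

\subsection{Annuli around a subgraph}

\begin{lemma}\label{lem:levels}
Let $K,K'\subset Y$ be compact path-connected sets at distance greater than
$1$. Suppose that their fundamental groups have non-cyclic images in
$\pi_1(Y)$. Then $N_1(K)$ contains finitely many disjoint annuli, essential in
$Y$, whose moduli have sum at least $1/(64\area N_1(K))$.
\end{lemma}

\begin{proof}
Choose a smooth function $u$ on $Y$ with $|\nabla u|\le2$ which differs from
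the distance to $K$ by less than $1/4$. Then $u^{-1}[\frac14,\frac34]$ is a
compact subset of $N_1(K)$. We have $u<\frac14$ on $K$ and $u>\frac34$ on
$K'$.

Let $t\in[\frac14,\frac34]$ be a regular value. Suppose that every component
of $u^{-1}(t)$ bounds a disc or a once-punctured disc. Since $\chi(Y)<0$, any
two of these closed regions are nested or disjoint. The complement of their
union is therefore connected, and $u-t$ has constant sign on it. The sets $K$
and $K'$ miss $u^{-1}(t)$, and neither can lie in one of the regions. So both
lie in the complement, which is a contradiction. Hence some component of
$u^{-1}(t)$ bounds neither a disc nor a once-punctured disc.

By Sard's theorem, there are finitely many disjoint closed intervals of
regular values in $[\frac14,\frac34]$ whose lengths $l_j$ have sum at least
$\frac14$. The preimage of the $j$th interval has a component $A_j$ which is
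an essential annulus. By Dirichlet's principle,
\[
 \modu A_j\ge\frac{l_j^2}{\int_{A_j}|\nabla u|^2}\ge\frac{l_j^2}{4\area A_j}.
\]
The assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:annuli}]
Let $H$ be as in Lemma \ref{lem:graph}. Deleting a vertex decreases $e-v$ by
at most $C_3$. After fewer than $m/(2C_3)$ deletions we thus still have
$e-v>m/2$, and Lemma \ref{lem:cycles} applies with $\eta=1/(2C_2)$. It gives a
connected subgraph with $b_1=2$ and $O(\log m)$ edges. Its image $K$ in $Y$
satisfies
\begin{equation}\label{eq:area}
 \area N_4(K)\le C_4\log m.
\end{equation}

Set $c_1=\alpha/(4C_3)$. First delete the vertices in $N_2(W)$. By
\eqref{eq:count}, there are at most $m/(4C_3)$ of them. Then find a set $K_1$
as above and delete the vertices in $N_3(K_1)$. By \eqref{eq:count} and
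\eqref{eq:area}, there are at most $\alpha^{-1}C_4\log m$ of them. Continuing
in this way, we obtain sets $K_1,\dots,K_N$ with
\[
 N\ge\frac{\alpha m}{4C_3C_4\log m}.
\]
Choose $m_0$ so that $N\ge2$ whenever $m\ge m_0$.

The distance from $K_j$ to $W$ is greater than $2-3\delta$, and the distance
between two of the $K_j$ is greater than $3-3\delta$. So the sets $N_1(K_j)$
are disjoint and miss $W$. By Lemma \ref{lem:graph}(3), we can apply Lemma
\ref{lem:levels} to each $K_j$, taking any other one as $K'$. The moduli of
the resulting annuli have sum at least $N/(64C_4\log m)$, which is at least
$c_2m/(\log m)^2$.
\end{proof}

\section{Tensors on the open moduli space}\label{sec:open}

For a tuple $b=(b_1,\dots,b_k)$ of positive integers, set
$\E_b=\bigotimes_i\E_{b_i}$ and $|b|=\sum_ib_i$. We regard a section of $\E_b$
as a family of differentials in $k$ variables $z_1,\dots,z_k$, of degree $b_i$
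in $z_i$. Let $\delta_h$, $0\le h\le g/2$, be the boundary divisors of the
stack $\bM_g$.

\subsection{Poles along the boundary}

\begin{lemma}\label{lem:poles}
Let $g\ge3$. Every holomorphic section $s$ of $\E_b$ on $\M_g$ is meromorphic
on $\bM_g$. For $h\ge1$, its pole along $\delta_h$ has order at most
$|b|/(g-2)$. If $s$ has no pole along $\delta_1$, the same bound holds for
$h=0$.
\end{lemma}

\begin{proof}
The boundary of the Satake compactification of the moduli space of curves has
codimension at least $2$; see \cite{HM}. Normalize this compactification in a
fine moduli space of curves with level structure, and extend $\E_b$ to a
reflexive coherent sheaf there. Holomorphic sections of a reflexive sheaf on a
normal space extend across analytic sets of codimension $2$ \cite{Se}. Hence
$s$ is algebraic by GAGA.

Suppose that $s$ has a pole of order $\nu\ge1$ along $\delta_h$, where
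$h\ge1$. Attach a fixed general pointed curve of genus $h$ to a moving point
$p$ of a general curve $X$ of genus $g-h$. On this family, parametrized by
$X$, the bundle $\mathcal O(\delta_h)$ has degree $2-2(g-h)\le2-g$. The
leading coefficient of $s$ is a nonzero section of $\E_b(\nu\delta_h)$ on $X$.
Evaluate it at fixed general points $z_1,\dots,z_k$ on suitable components.
The dualizing sheaf of the glued curve restricts to $\omega_X(p)$ on $X$. So
we obtain a nonzero meromorphic section of $\mathcal O(\nu\delta_h)$ on $X$,
whose only poles are at $p=z_i$ and have order at most $b_i$. Therefore
$|b|+\nu(2-g)\ge0$.

For $h=0$, identify a moving point $p$ of a general curve $X$ of genus $g-1$
with a fixed general point $p'$. This family meets $\delta_1$ at $p=p'$, and
meets no $\delta_h$ with $h\ge2$. The degree of $\mathcal O(\delta_0)$ on it
is $2-2g$; see \cite{HM}. If $s$ has no pole along $\delta_1$, its leading
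coefficient is regular at $p=p'$ as well, and the same argument applies.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:tensor} and Corollary \ref{cor:model}}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
The existence statement is Proposition \ref{prop:theta}(2). Let $a$ be the
$k$-tuple $(2,\dots,2)$ or $(1,\dots,1)$, and let $s$ be a nonzero holomorphic
section of $\E_a$ on $\cN$. If $2k\ell\ge g-2$, then $k\ge g/(6\ell)$. So we
may assume that $\ell|a|<g-2$.

The elementary symmetric functions of the local branches of $s$ are
holomorphic sections $s_j$ of $\E_{ja}$ on $\M_g$. Let $t=\tau^\ell$ be the
node parameter at a general point of $\delta_h$, where $h\ge1$. The branches
of $s$ are holomorphic on $U_\ell\setminus\{\tau=0\}$. By Lemma
\ref{lem:poles} applied to the $s_j$, their values at points $z_i$ away from
the node are $O(|\tau|^{-\ell|a|/(g-2)})$. Since the exponent is greater than
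$-1$, the branches extend across $\tau=0$. In particular no $s_j$ has a pole
along $\delta_1$, so the same argument applies to $\delta_0$. By Hartogs'
theorem, the branches extend over $U_\ell$ for every chart $U$.

The pullback of $\omega$ under the map $\bM_{g,k}\to\bM_{g,1}$ which keeps
only $z_i$ is a subsheaf of $L_i$. Also, each node parameter of $\bM_g$ pulls
back to a product of node parameters of $\bM_{g,k}$, up to a unit. Therefore
the $s_j$ define a nonzero multiform of weight $a$ and level $\ell$ on
$\bM_{g,k}$. Here $\beta\le\sqrt{2\ell}\,k\le g$. Theorem \ref{thm:multi}
gives $g\le C\sqrt{2\ell}\,k\log(2g)$. In both cases \eqref{eq:range} fails if
$c$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:model}]
Since $\cN$ is smooth and $Z$ is projective, the dominant rational map from
$\cN$ to $Z$ is defined outside a subset of codimension at least $2$. Tensors
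on $Z$ therefore pull back injectively to tensors on $\cN$, and Theorem
\ref{thm:tensor} gives the first assertion. The last assertion follows from
$h^{2,0}(Z)=0$ and the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

\end{document}
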